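# Asymptotic stability of the Ginzburg–Landau vortex for the Gross–Pitaevskii equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the orbit of the degree-one vortex of the planar Gross–Pitaevskii equation is asymptotically stable in the energy space. No symmetry, decay or additional regularity is assumed. We also show that the vortex itself, as opposed to its orbit, is not stable. This answers two questions of Gravejat, Pacherie and Smets.

## 1. Introduction

The Gross–Pitaevskii equation
$$i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0,\qquad x\in\mathbb R^2,\tag{1}$$
has the stationary vortex solution $V=\rho(r)e^{i\vartheta}$. Its natural energy space was introduced in [GPS]. With $V^*$ the complex conjugate of $V$, put
$$\|\Psi\|_H^2=\int|\nabla(\Psi V^*)|^2+(1-\rho^2)|\nabla\Psi|^2,\qquad \mathcal E=\{\Psi\in H:\ 1-|\Psi|^2\in L^2\},$$
$$d(\Psi_1,\Psi_2)=\|\Psi_1-\Psi_2\|_H+\big\||\Psi_1|^2-|\Psi_2|^2\big\|_{L^2}.$$
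We write $\langle z,z'\rangle=\operatorname{Re}(z^*z')$. Fix a smooth radial nonincreasing cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$.

### Previous results

The best nonlinear result so far is orbital stability.

**Theorem A** (Gravejat–Pacherie–Smets [GPS, Theorem 2 and Propositions 3, 4, 7]). *For $\Psi_0\in\mathcal E$, equation (1) has a unique solution $\Psi\in C(\mathbb R;\Psi_0+H^1)$. If $\delta=d(\Psi_0,V)$ is small, there are $C^1$ functions $a(t)\in\mathbb R^2$ and $\gamma(t)\in\mathbb R$ such that*
$$\xi(t)=e^{-i\gamma(t)}\Psi(t,\cdot+a(t))-V$$
*satisfies $d(V+\xi(t),V)\le C\delta$ for all $t$, and*
$$\int\chi\langle\xi,\partial_1V\rangle=\int\chi\langle\xi,\partial_2V\rangle=\int\chi\langle\xi,iV\rangle=0.\tag{2}$$
*The parameters are locally uniquely determined by (2), and $|a(0)|+|\gamma(0)|\le C\delta$.*

Two questions are left open in [GPS]. Is $V$, or at least its orbit, asymptotically stable? Is $V$ stable, and not only orbitally stable?

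For the linearized equation, growing modes were excluded in [WX, dPFK]. In the equivariant class, Collot–Germain–Pacherie [CGP] and Lührmann–Schlag–Shahshahani [LSS] constructed the distorted Fourier transform. In the same class, [CGP] proves linear decay and the absence of embedded eigenvalues.

Nonlinear asymptotic stability is known for the one-dimensional black soliton [GS]. It is also known for equivariant, weighted perturbations of the vortex in a different model, the self-dual abelian Higgs model [LPPSS]. I know of no such result for (1), even for smooth, compactly supported, equivariant perturbations.

### New results

**Theorem 1.** *For every $\beta>0$ there are $\delta_0,C>0$ such that, if $\Psi_0\in\mathcal E$ and $\delta=d(\Psi_0,V)\le\delta_0$, then*
$$\int_{\mathbb R}\Big(|\dot a|^2+|\dot\gamma|^2+\|\xi\|_{H^1(B_3)}^2+\int_{|x|>2}\frac{|\nabla(\xi/V)|^2+(|V+\xi|^2-\rho^2)^2}{|x|^{1+\beta}}\,dx\Big)dt\le C\delta^2 .$$
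*As $t\to\pm\infty$ we have $\dot a\to0$, $\dot\gamma\to0$, and*
$$e^{-i\gamma(t)}\Psi(t,\cdot+a(t))\to V$$
*weakly in $H$ and strongly in $H^s_{\rm loc}$ for every $s<1$.*

**Theorem 2.** *There are data $\Psi_0\in\mathcal E$ arbitrarily close to $V$ for which every $e^{ic}V$, $c\in\mathbb R$, is the $L^2_{\rm loc}$ limit of $\Psi(t_n)$ along some sequence $t_n\to\infty$. In particular, $V$ is not stable in $(\mathcal E,d)$.*

The proof also excludes embedded eigenvalues in all angular sectors (Proposition 8).

### Method

We start from the idea used by Ibrahim, Melcher and Shimizu [IMS] for the Bloch wall. One works in the frame defined by the soliton and builds the virial on the geometric momentum, so that the dangerous nonlinear terms become exact derivatives. A linear estimate near the soliton then closes the argument, as in [KMM, CM]. Here the frame is $\Psi/V$, and Haldane's momentum is replaced by the current minus a phase gradient.

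Two dimensions bring a new obstruction. Equation (1) has travelling waves of arbitrarily small energy [BGS], and along such a wave the cubic error in the radial virial diverges logarithmically. We therefore do not fix a multiplier. The time integral of the momentum flux is an almost divergence-free symmetric tensor, and we apply the maximum principle to its Airy stress function. At a contact point with a cone-like barrier the flux is small, so the solution is small there and the cubic terms are harmless. This step was suggested by Graf's vector field [Gr], Serre's divergence-free positive tensors [S], and comparison with cones [CEG].

### Conventions

We may assume $\beta\le1/20$. Put
$$\nu=\beta/4,\qquad\sigma=\nu/10,\qquad\mu=\sigma/100.$$
Implicit constants depend only on $\beta$, and $\delta$ is small. Let $\omega=\langle x\rangle^{-4}$. Let $\kappa\ge0$ be a radial mollifier supported in $B_1$, and $\kappa_\ell=\ell^{-2}\kappa(\cdot/\ell)$.

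We use the following facts from [HH, GPS]. The vortex is smooth, $\rho(0)=0$, and $\rho'>0$ on $[0,\infty)$. At infinity,
$$1-\rho^2=r^{-2}+O(r^{-4}),\qquad \rho'\sim r^{-3},\qquad\rho''=O(r^{-4}).$$
The space $H$ embeds in $H^1_{\rm loc}$ and in $L^2(\langle x\rangle^{-6}dx)$.

## 2. The equation in the frame of the vortex

Let $\mathsf L\xi=-\Delta\xi-(1-\rho^2)\xi+2\langle V,\xi\rangle V$. Then
$$i\partial_t\xi-\mathsf L\xi=i\dot a\cdot\nabla V+\dot\gamma V+\mathcal Q,\tag{3}$$
where $\mathcal Q=i\dot a\cdot\nabla\xi+\dot\gamma\xi+|\xi|^2V+(2\langle V,\xi\rangle+|\xi|^2)\xi$. Differentiating (2) and using the Sobolev inequality gives
$$|\dot a|+|\dot\gamma|\lesssim\|\xi\|_{L^2(B_2)},\qquad\|\mathcal Q\|_{L^2(B_R)}\le C_R\delta\|\xi\|_{H^1(B_R)}\quad(R\ge2).\tag{4}$$

Put $D=\partial_t-\dot a\cdot\nabla$. The function $\tilde\Psi=\Psi(t,\cdot+a)$ solves (1) with $D$ in place of $\partial_t$. Define
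$$w=e^{i\gamma}\big(1+(1-\chi)\xi/V\big),\qquad\eta=|w|^2-1,\qquad\lambda(t)=\|\xi(t)\|_{H^1(B_3)}.$$
Thus $w=\tilde\Psi/V$ for $|x|\ge2$. We measure sizes by the nonnegative functions $u,k,\alpha$ given by
$$u^2=\omega*(|\nabla w|^2+\eta^2)+\lambda^2\omega,\qquad k=\frac{u+\lambda}{\langle x\rangle},\qquad\alpha(t,x)=\min_{|c|=1}\|w(t)-c\|_{L^2(B(x,10))}.$$
Theorem A and the Poincaré inequality give
$$\|u\|_{L^2}+\|u\|_{L^\infty}\lesssim\delta,\qquad\alpha\lesssim u .$$
Moreover $\omega*u^2\lesssim u^2$, and $u$ varies by a bounded factor on unit balls.

In Sections 2 and 3, $f=O(q)$ means $\|f\|_{L^2(B(x,1))}\lesssim q(x)$ for all $x$. The notation $f=O_1(q)$ means the same with the $L^1$ norm.

Since $\alpha$ is small, $\kappa*w$ does not vanish. Let $\theta$ be its continuous argument, normalized by $\theta(t,0)=\gamma(t)$. As in [Ge], write $w=e^{i\theta}(1+h)$ with $h=h_1+ih_2$. On $B(x,8)$ we have
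$$|\nabla\theta|+|\nabla^2\theta|+\|h\|_{L^2}\lesssim\alpha(x),\qquad\|h\|_{H^1}\lesssim u(x).$$
By the Gagliardo–Nirenberg inequality, $|h|^2+|h|^3=O(\alpha u)$.

We make a normal form correction of the type used in [GNT]. With $\tilde\eta=|\tilde\Psi|^2-\rho^2$, set
$$b=\tfrac12\kappa*(\tilde\eta-2h_1),\qquad Z=Z_1+iZ_2=(h_1+b)+i(\theta+h_2).$$
Write $U=(Z_1,\nabla Z)$, $e[Z]=|U|^2$ and $\mathcal LZ=iDZ+\Delta Z-2Z_1$.

**Lemma 3.** *We have $U=O(u)$ and*
$$u^2\lesssim\omega*(e[Z]+k^2).\tag{5}$$
*Moreover $\mathcal LZ\in L^2_{\rm loc}$, and*
$$\mathcal LZ=N_1+i\operatorname{div}N_2,\qquad N=(N_1,N_2)=O(\alpha u+k),\tag{6}$$
$$\langle\mathcal LZ,\nabla Z\rangle=Dc+\operatorname{div}(\mathcal C_0+\mathcal G)+\nabla\operatorname{div}c'+F.\tag{7}$$
*Here $N$ is real, $\mathcal C_0$ is symmetric, and*
$$c,\ c',\ \mathcal C_0=O_1(\alpha u^2+ku),\qquad c=O_1(u^2),\qquad\mathcal G=O_1(ku),\qquad F=O_1(ku/\langle x\rangle).$$

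*Proof.* Let $\mathcal R=iDw+\Delta w-\eta w$. For $|x|\ge2$,
$$\mathcal R=-2\frac{\nabla V}{V}\cdot\nabla w+i\dot a\cdot\frac{\nabla V}Vw-(1-\rho^2)\eta w,$$
while $\|\mathcal R\|_{L^2(B_3)}\lesssim\lambda$ by (3) and (4). Hence, with $\mathbf A=(1-\chi)x^\perp/|x|^2$,
$$\mathcal R=-2i\mathbf A\cdot\nabla w-(\dot a\cdot\mathbf A)w+O(k/\langle x\rangle)=O(k).\tag{8}$$
It follows that $|D\theta|\lesssim|\kappa*Dw|\lesssim u+k$.

Since $\tilde\eta-2h_1=|h|^2+O(\langle x\rangle^{-2}u)$, the function $b$ and its spatial derivatives are bounded by $C(\alpha^2+\langle x\rangle^{-2}u)$. Therefore
$$\nabla Z-e^{-i\theta}\nabla w=\nabla b-ih\nabla\theta\quad\text{and}\quad Z_1-\tfrac12\eta\quad\text{are }\ O(\alpha u+\langle x\rangle^{-2}u).\tag{9}$$
This gives $U=O(u)$. It also gives (5), after absorbing a term $C\delta^2\,\omega*u^2$.

*Proof of (6).* For $Z^0=h+i\theta=Z-b$, direct substitution gives
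$$\mathcal LZ^0=hD\theta-2i\nabla\theta\cdot\nabla h-ih\Delta\theta+|\nabla\theta|^2(1+h)+|h|^2+\eta h+e^{-i\theta}\mathcal R=O(\alpha u+k).$$
So $N_1=\operatorname{Re}\mathcal LZ^0+\Delta b-2b$ has the required size. Next,
$$\operatorname{Im}\mathcal LZ=(1-\kappa*)\operatorname{Im}\mathcal LZ^0+\kappa*(\tfrac12D\tilde\eta+\Delta Z_2).$$
The operator $1-\kappa*$ is the divergence of a convolution with an $L^1$ kernel supported in $B_1$. This handles the first term.

The current $J(w)=\langle iw,\nabla w\rangle$ satisfies
$$J(w)=\nabla Z_2+p,\qquad p=\eta\nabla\theta+\langle ih,\nabla h\rangle=O_1(\alpha u).$$
Conservation of mass and $\operatorname{div}J(V)=0$ give
$$\tfrac12D\tilde\eta=-\operatorname{div}\big(J(\tilde\Psi)-J(V)+\tfrac12(1-\rho^2)\dot a\big).$$
For $|x|\ge2$ we have $J(\tilde\Psi)-J(V)=\rho^2(J(w)+\eta\mathbf A)$. So the vector field in brackets is $\nabla Z_2+O_1(\alpha u+k)$, and (6) follows.

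*Proof of (7).* The following identities hold in distributions, as one sees by mollifying in $x$:
$$\langle\mathcal LZ,\partial_jZ\rangle=D(Z_1\partial_jZ_2)-\partial_j(Z_1DZ_2)+\partial_l\langle\partial_lZ,\partial_jZ\rangle-\partial_j\big(\tfrac12|\nabla Z|^2+Z_1^2\big),$$
$$\langle\mathcal R,\partial_jw\rangle=\tfrac12D\langle iw,\partial_jw\rangle-\tfrac12\partial_j\langle iw,Dw\rangle+\partial_l\langle\partial_lw,\partial_jw\rangle-\partial_j\big(\tfrac12|\nabla w|^2+\tfrac14\eta^2\big).$$
The products containing $D$ pair $H^1_{\rm loc}$ with $H^{-1}_{\rm loc}$.

Subtract the two identities. By (9), the last two terms of each contribute the divergence of a symmetric tensor of size $O_1(\alpha u^2+ku)$. For $\partial\in\{D,\partial_1,\partial_2\}$ we have
$$Z_1\partial Z_2-\tfrac12\langle iw,\partial w\rangle=c[\partial]-\tfrac12\partial(Z_2-h_1h_2),\qquad c[\partial]=b\,\partial Z_2-\tfrac12|h|^2\partial\theta .$$
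So the first two terms contribute $Dc[\partial_j]-\partial_jc[D]$. Take $c_j=c[\partial_j]$. Since $DZ_2=\Delta Z_1-2Z_1-N_1$,
$$c[D]=\operatorname{div}(b\nabla Z_1)+O_1(\alpha u^2+ku).$$

Finally, insert (8) in $\langle\mathcal R,\partial_jw\rangle$, and use $2\langle i\partial_lw,\partial_jw\rangle=\partial_lp_j-\partial_jp_l$ and $2\langle w,\partial_jw\rangle=\partial_j\eta$. Moving these derivatives onto $\mathbf A$ gives
$$\langle\mathcal R,\nabla w\rangle=\operatorname{div}O_1(ku)+O_1(ku/\langle x\rangle).\qquad∎$$

## 3. The time-integrated momentum flux

Put $\omega_{z,\ell}=\omega((\cdot-z)/\ell)$ and $\|f\|_{z,\ell}^2=\int\omega_{z,\ell}|f|^2$. Convolutions with integrable, rapidly decreasing kernels at scales $\lesssim\ell$ are bounded in this norm. Call $\varphi\in C_c^\infty(B(z,\ell))$ *adapted to $B(z,\ell)$* if $|\nabla^j\varphi|\le\ell^{-j}$ for $0\le j\le3$.

For dyadic $m$ with $1\le m\le\ell$, let $P=P_m$ be the Fourier multiplier with symbol $\chi(m\,\cdot)$. Let $Q=Q_m=1-P_m$ and $Y=QZ$. Then
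$$Q_m=Q_mQ_{m'}\quad(m'\ge2m),\qquad\|Y\|_{z,\ell}\lesssim m\|\nabla Y\|_{z,\ell}.$$
Define the following functions of $t$, which depend on $(z,\ell,m)$:
$$E=\int\omega_{z,\ell}\,e[Y],\qquad\mathfrak e=m^{-1/2}\|u\|_{z,\ell}^2+m^{1/2}\|k\|_{z,\ell}^2,$$
$$\mathfrak r=\frac m\ell E+\frac\ell m\mathfrak e,\qquad\mathfrak b=\min\{E+\mathfrak e,\ \|u\|_{z,\ell}^2\}.$$
Given $I=[t_1,t_2]$, write $\overline f=\int_If\,dt$ and $f_\partial=f(t_1)+f(t_2)$. Finally, set
$$(\Sigma_m)_{jl}=\langle\partial_jY,\partial_lY\rangle,\qquad\mathcal C=-\mathcal C_0+\tfrac12(N_1Z_1-N_2\cdot\nabla Z_2)\,\mathrm{Id},\qquad S_m=\overline{\Sigma_m}+\overline{\mathcal C}.$$
The matrix $\Sigma_m$ is nonnegative. The matrix $\mathcal C=O_1(\alpha u^2+ku)$ is symmetric and does not depend on $m$.

**Proposition 4.** *If $\varphi$ is adapted to $B(z,\ell)$, then*
$$\Big|\int S_m\nabla\varphi+\int\overline F\varphi\Big|\lesssim\ell^{-1}\,\overline{\mathfrak r+|\dot a|\mathfrak b}+\mathfrak b_\partial.\tag{10}$$
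*If also $\varphi\ge0$, and $\alpha_{\max}=\sup_{I\times B(z,2\ell)}\alpha$, then*
$$\int\varphi\,\overline{e[Y]}\lesssim\int\varphi\operatorname{tr}\overline{\Sigma_m}+\overline{\mathfrak r}+m\mathfrak b_\partial,\tag{11}$$
$$\int\varphi\,|\overline{\mathcal C}|\lesssim\alpha_{\max}\int\varphi\operatorname{tr}\overline{\Sigma_m}+\overline{\mathfrak r}+m\mathfrak b_\partial.\tag{12}$$

*Proof.* We begin with two estimates at a fixed time $t\in I$.

*Terms with a low-frequency factor.* Let $\tilde P\in\{P,m\nabla P\}$, $W\in\{U,QU\}$ and $B=B(z,\ell)$. The kernel of $\tilde P$ is bounded by a multiple of $K_m=m^{-2}\langle x/m\rangle^{-10}$. Since $\|W\|_{L^2}\lesssim1$, the Cauchy–Schwarz inequality gives
$$K_m*|W|\lesssim m^{-1},\qquad K_m*(1_B|W|)\lesssim m^{-1}\omega_{z,\ell}.$$
Recall that $N=O(u^2+k)$. Use these two bounds against $u^2$, and Cauchy–Schwarz against $k$. This gives
$$\int_B|N||\tilde PW|+|\tilde PN||W|\lesssim m^{-1}\|u\|_{z,\ell}^2+\|k\|_{z,\ell}\|u\|_{z,\ell}\lesssim\mathfrak e.\tag{13}$$

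*Cubic terms.* By (5), $\alpha\lesssim u$ and $|PU|\lesssim m^{-1}$,
$$\alpha u^2\lesssim\alpha\,\omega*e[Y]+m^{-1}u\,(\omega*|PU|^2)^{1/2}+\omega*k^2 .$$
For $\varphi\ge0$, the function $\tilde\varphi(x)=\sup_{B(x,1)}\varphi$ satisfies $\omega*\tilde\varphi\lesssim\varphi+\ell^{-1}\omega_{z,\ell}$. Integrating against $\tilde\varphi$, or against $\omega_{z,\ell}$, we obtain for any $f=O_1(\alpha u^2+ku)$
$$\int\varphi|f|\lesssim\alpha_{\max}\int\varphi\,e[Y]+\mathfrak r,\qquad\int\omega_{z,\ell}(|f|+|N|^2)\lesssim E+\mathfrak e.\tag{14}$$

*Proof of (10).* If $iDY+\Delta Y=\mathsf f$, then
$$D\langle iY,\nabla Y\rangle+2\operatorname{div}\Sigma_m-\tfrac12\nabla\Delta|Y|^2=2\langle\mathsf f,\nabla Y\rangle-\nabla\langle\mathsf f,Y\rangle.\tag{15}$$
Here $\mathsf f=2Y_1+Q\mathcal LZ$, and the contribution of $2Y_1$ vanishes. For the rest, write
$$\langle Q\mathcal LZ,\nabla Y\rangle=\langle\mathcal LZ,\nabla Z\rangle-\langle\mathcal LZ,\nabla PZ\rangle-\langle P\mathcal LZ,\nabla Y\rangle,$$
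$$\langle Q\mathcal LZ,Y\rangle=Y_1QN_1-QN_2\cdot\nabla Y_2+\operatorname{div}(Y_2QN_2).$$

Test against $\varphi$. In the two terms containing $P$, use (6) and integrate by parts so that the extra derivative falls on $\varphi$ or on the low-frequency factor. By (13) these terms are $\lesssim m^{-1}\mathfrak e$. By (13) again, replacing $Y_1QN_1-QN_2\cdot\nabla Y_2$ with $N_1Z_1-N_2\cdot\nabla Z_2$ costs $C\ell^{-1}\mathfrak e$.

Now insert (7). By (14), the terms $\nabla\Delta|Y|^2$, $\nabla\operatorname{div}(Y_2QN_2)$, $\nabla\operatorname{div}c'$ and $\operatorname{div}\mathcal G$ each contribute at most $C\ell^{-1}\mathfrak r$. With $\pi=\frac12\langle iY,\nabla Y\rangle-c$, we have shown
$$\Big|\int\varphi\,\big(D\pi+\operatorname{div}(\Sigma_m+\mathcal C)-F\big)\Big|\lesssim\ell^{-1}\mathfrak r .$$
Since $\langle iY,\nabla Y\rangle=2Y_1\nabla Y_2-\nabla(Y_1Y_2)$, we have $|\int\varphi\pi|+\ell|\int\partial_j\varphi\,\pi|\lesssim\mathfrak b$. Integration over $I$ gives (10).

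*Proof of (11) and (12).* By (6),
$$\begin{aligned}D(Y_1Y_2)={}&|\nabla Y_2|^2-|\nabla Y_1|^2-2Y_1^2-Y_1QN_1-QN_2\cdot\nabla Y_2\\&+\operatorname{div}(Y_1\nabla Y_1-Y_2\nabla Y_2+Y_2QN_2).\end{aligned}$$
Test against $\varphi$ and integrate over $I$. Use (13), (14) and $\int_B|Y_1Y_2|\lesssim mE$, and absorb the term containing $\alpha_{\max}\lesssim\delta$. This gives (11). Then (12) follows from (14) and (11). ∎

## 4. Small flux implies small amplitude

For $s\ge1$, let $m(s)$ be the largest power of $2$ not exceeding $s^{1-\nu}$, and let $\ell(s)=s^{1-\sigma}$. Define the fluxes
$$f(z,s)=s^{-1}\overline{\|u\|_{z,s}^2},\qquad g(z,s)=s^{-1}\overline E(z,s,m(s)).$$
Note that $s\,g(z,s)\lesssim s'g(z',s')$ if $s\le s'$ and $|z-z'|\lesssim s'$.

Fix $T\ge1$ and put
$$M^2=\sup_{|I|\le T}\int_I\int\langle x\rangle^{-1-\beta}u^2,\qquad G_R=\sup_{|I|\le T}\ \sup_{r\ge R}g(0,r).$$
Until the bootstrap is closed in Section 7, we assume
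$$M^2+G_1\le2.\tag{16}$$
For $|I|\le3T$ and $r\ge2$, the definitions give
$$\overline{\lambda^2}\lesssim M^2,\quad\overline{\|u\|_{0,r}^2}\lesssim r^{1+\beta}M^2,\quad\overline{\|k\|_{0,r}^2}\lesssim M^2\log r,\quad\overline{\mathfrak e}(0,r,m(r))\lesssim r^{3/5}M^2.\tag{17}$$

**Lemma 5.** *For $1\le s\le L$,*
$$f(z,s)\lesssim s^{2\nu}\sup_{s\le s'\le(8L)^{1+2\nu}}g(z,s')+\frac sLf(z,L)+s^{-1}\overline{\|k\|_{z,s}^2}.$$

*Proof.* By (5) it suffices to estimate $U$. Take dyadic $q_0\in(s/2,s]$ and $q_1\in(L/2,L]$, and write
$$U=Q_{q_0}U+\sum_{q_0\le q<q_1}(P_q-P_{2q})Q_{4q}U+P_{q_1}U.$$
If $\tilde P$ has a Schwartz kernel at scale $q\gtrsim s$, then $|\tilde PW(x)|\lesssim q^{-1}\|W\|_{x,q}$. Hence $\|\tilde PW\|_{z,s}\lesssim(s/q)\|W\|_{z,q}$.

For $s'=(8q)^{1+2\nu}$ we have $m(s')\ge4q$. So the $q$-th term has norm $\lesssim(s/q)(s'g(z,s'))^{1/2}$ in $L^2(I;\|\cdot\|_{z,s})$. The first term obeys the same bound with $q=q_0$, and the last has norm $\lesssim (s/L)(Lf(z,L))^{1/2}$. Sum the geometric series. ∎

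**Lemma 6.** *Let $1\le|I|\le3T$, let $r$ be large, and let $\ell=\ell(r)$. Suppose that $r^{1-\sigma/2}\le|z|\le3r$ and*
$$g(z,\ell)+(\|u\|_{z,\ell}^2)_\partial\le r^{-\sigma/2}.$$
*Then $\sup_{t\in I}\alpha(t,z)\lesssim r^{-\sigma/16}$.*

*Proof.* For $1\le s\le\ell$, put $g^+(s)=\sup_{s\le s'\le\ell}g(z,s')$ and $m=m(s)$.

We first bound the error $\mathfrak e$. Split space at $|x|=|z|/2$ and use (17):
$$\overline{\|k\|_{z,s}^2}\lesssim|z|^{-2}(r^{1+\beta}+s^2)+(s/|z|)^4\log r.$$
Hence $m^{-1/2}\overline{\|k\|_{z,s}^2}\lesssim r^{-1/5}$.

Let $L=r^{9/10}$, so that $(8L)^{1+2\nu}\le\ell$. For $s\ge L$, (17) gives $s^{-2/5}f(z,s)\lesssim r^{-1/5}$. For $s\le L$, Lemma 5 then gives $s^{-2/5}f(z,s)\lesssim s^{-1/3}g^+(s)+r^{-1/5}$. Since $sm^{-3/2}\lesssim s^{-2/5}$, we conclude that
$$m^{-1}\overline{\mathfrak e}(z,s,m)\lesssim s^{-1/3}g^+(s)+r^{-1/5}.\tag{18}$$

Let $K$ be large and $s\le\ell/K$. With $y=x-z$ and $\chi'=\chi(y/(Ks))$, put $X=\chi'y/\sqrt{s^2+|y|^2}$. The matrix $\nabla X$ is symmetric, and
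$$\nabla X\ge\big(s^{-1}\chi'\omega_{z,s}-C(Ks)^{-1}\omega_{z,Ks}\big)\mathrm{Id},\qquad s^{-1}(1-\chi')\omega_{z,s}\le C(Ks)^{-1}\omega_{z,Ks},$$
with $C$ independent of $K$.

Up to factors depending on $K$, the functions $X_j$ and $\chi'\omega_{z,s}$ are adapted to $B(z,3Ks)$. On that ball $\int|\overline F|\le C_K|z|^{-1}\overline{\mathfrak e}$. Apply (10) to the $X_j$, estimate $\overline{\mathcal C}$ by (12), and apply (11) to $\chi'\omega_{z,s}$. With (18) and $|\dot a|\lesssim\delta$, this gives
$$g(z,s)\le C_0\,g(z,Ks)+C_K(\delta+s^{-\nu})g^+(s)+C_Kr^{-\sigma/2},$$
where $C_0\ge1$ is independent of $K$.

Choose $K$ with $2C_0\le K^{\sigma/4}$. Then choose $s_0$ large and $\delta$ small, so that
$$g^+(s)\le2C_0\,g^+(Ks)+2C_Kr^{-\sigma/2}\qquad(s_0\le s\le\ell/K).$$
By hypothesis $g^+(\ell/K)\lesssim r^{-\sigma/2}$. Iteration gives $g^+(s_0)\lesssim r^{-\sigma/4}$. Lemma 5 now yields
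$$\int_I\alpha(t,z)^2dt\lesssim f(z,s_0)\lesssim r^{-\sigma/4}.$$

Finally, $w$ is bounded in $H^1(B(z,11))$ and $\partial_tw$ is bounded in $H^{-1}(B(z,11))$. So $\alpha(\cdot,z)$ is uniformly $\frac12$-Hölder, which implies $\sup_I\alpha^4\lesssim\int_I\alpha^2$. ∎

## 5. The exterior estimate

**Proposition 7.** *Assume (16). Then $G_1\lesssim\delta^2+M^2$, and for $R\ge1$ and $|I|\le T$,*
$$\int_I\int_{B_R}u^2\lesssim R^{1+\beta/2}\delta^2+R^{4/5}M^2.\tag{19}$$

*Proof.* It suffices to show that, for all large dyadic $R$,
$$G_R\lesssim\delta^2+R^{-1/4}M^2.\tag{20}$$
Indeed, (19) then follows from (17) and Lemma 5 with $z=0$ and $L\to\infty$. Bounded radii are controlled by $M^2$.

**Step 1. Choice of the time interval.** Fix a small $\epsilon>0$. Implicit constants in this proof do not depend on $\epsilon$ or $R$. Let $r$ range over the dyadic numbers in $[R,\epsilon T]$.

Given $I_0$ of length $T$, choose $I\supset I_0$ with endpoints in the two adjacent intervals of length $T$. By averaging and (17), we can arrange that $d_r=(E+\mathfrak e)_\partial(0,r,m(r))$ satisfies
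$$\sum_rd_r\lesssim\frac1T\sum_r(rG_R+r^{3/5}M^2)\lesssim\epsilon G_R+R^{-1/4}M^2.\tag{21}$$
Put
$$\Xi_r=r^{-\mu}(G_R+\delta^2)+r^{-1/4}M^2 .$$

**Step 2. A divergence-free tensor.** Fix $r$. Write $m=m(r)$, $\ell=\ell(r)$ and $\square=[-10r,10r]^2$. The kernel
$$\varphi_r=\kappa_{\ell(1)}*\kappa_{\ell(2)}*\kappa_{\ell(4)}*\dots*\kappa_{\ell(r)}$$
is radial, and $\ell^2\varphi_r$ is a bounded multiple of a function adapted to $B_{3\ell}$. For any field $v$, put $v^\sharp(x)=\varphi_r*v(x)+\varphi_r*v(-x)$.

For $z\in\square$, (17) bounds the errors of Proposition 4 at $(z,3\ell,m)$:
$$\overline{\mathfrak r+|\dot a|\mathfrak b}+m\mathfrak b_\partial\lesssim r^{1-\nu+\sigma}(G_R+\delta^2)+r^{3/5+\nu}M^2\lesssim r^{1-3\sigma}\,\Xi_r.\tag{22}$$
Here we used $|\dot a|\mathfrak b\lesssim\lambda\|u\|_{0,r}$.

The contribution of $\overline F$ to $\operatorname{div}S_m^\sharp(z)$ is $\int(\varphi_r(z-y)-\varphi_r(z+y))\overline F(y)\,dy$. Its size is at most
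$$C\ell^{-2}\int\min(1,|y|/\ell)\,|\overline F|\lesssim\ell^{-12/5}\int\langle y\rangle^{-8/5}\,\overline{u^2+\lambda u}\lesssim\ell^{-12/5}M^2.$$
Also $\ell^{-2}\int_\square\mathfrak b_\partial(z,3\ell,m)\,dz\lesssim d_r$. Define the even continuous function
$$\Lambda(x)=|\operatorname{div}S_m^\sharp(x)|+r^{-\mu}\big((u^2)_\partial(x)+(u^2)_\partial(-x)\big).$$
By (10) and (22), $\int_\square\Lambda\lesssim\Xi_r+d_r$.

Define a diagonal matrix $\Gamma$ on $\square$ by
$$\Gamma_{11}(x)=2\int_{-10r}^{10r}\Lambda(y,x_2)\,dy-\int_0^{x_1}(\operatorname{div}S_m^\sharp)_1(y,x_2)\,dy,$$
and by the analogous formula for $\Gamma_{22}$. Thus $\Gamma$ is even, and $\Gamma_{11}$ lies between one and three times $\int_{-10r}^{10r}\Lambda(y,x_2)\,dy$. Set
$$S=S_m^\sharp+\Gamma+C_1r^{-1}\Xi_r\,\mathrm{Id}.$$
This tensor is continuous, even, symmetric and divergence-free on $\square$.

Let $\hat\alpha(z)\lesssim\delta$ be the supremum of $\alpha$ over $I\times(B(z,6\ell)\cup B(-z,6\ell))$. If $C_1$ is large, then (11), (12) and (22) give
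$$\operatorname{tr}S\gtrsim\overline{e[Y]}^{\,\sharp}+\operatorname{tr}\Gamma\ge0,\qquad S\ge-C\hat\alpha\,(\operatorname{tr}S)\,\mathrm{Id}.\tag{23}$$

For a symmetric tensor field $S'$, define
$$\Phi[S'](x)=\int_0^1(1-s)\,x^\perp\cdot S'(sx)x^\perp\,ds.$$
This is linear and monotone in $S'$. Since $\operatorname{div}S=0$, the function $\Phi_r=\Phi[S]$ is the Airy function of $S$. It is $C^2$ and even, it vanishes at $0$, and
$$\nabla^2\Phi_r=\begin{pmatrix}S_{22}&-S_{12}\\-S_{12}&S_{11}\end{pmatrix}.$$
So $\nabla^2\Phi_r$ and $S$ have the same eigenvalues, and $\Phi_r$ is subharmonic.

Put $A_r=(2r)^{-1}\max_{|x|\le2r}\Phi_r\ge0$. On a square, the embedding $W^{2,1}\subset L^\infty$ bounds a function, modulo affine functions, by the $L^1$ norm of its Hessian. The constant is scale invariant. Since $2\Phi_r(x)=\Phi_r(x)+\Phi_r(-x)-2\Phi_r(0)$, we get
$$A_r\lesssim r^{-1}\int_\square|S|\lesssim g(0,r)+\Xi_r+d_r\lesssim1.\tag{24}$$

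**Step 3. The maximum principle.** We claim that
$$\Phi_r(x)\le\psi(x):=A_r\big(|x|+r^{-\mu}\sqrt{r|x|}\big)\qquad(|x|\le2r).\tag{25}$$
Suppose not. Then $A_r>0$, and $\Phi_r-\psi$ has a positive maximum at a point $z\neq0$. Since $\psi\ge2rA_r$ for $|x|\ge2r-r^{1-\mu}$, we have $s:=|z|<2r-r^{1-\mu}$.

At $z$ we have $\nabla^2\Phi_r\le\nabla^2\psi$. Put $q=\frac14A_rr^{1/2-\mu}s^{-3/2}$. Then the least eigenvalue of $S(z)$ is at most $-q$, and $\operatorname{tr}S(z)\le A_r/s+q$. By (23), $q\le C\hat\alpha(z)(A_r/s+q)$. As $\hat\alpha$ is small, this gives $r^{-\mu}(r/s)^{1/2}\lesssim\hat\alpha(z)$. Therefore
$$s\ge r^{1-2\mu},\qquad\hat\alpha(z)\gtrsim r^{-\mu}.\tag{26}$$

Let $L\le r^{1-2\mu}/4$. On $B(z,2L)$ we have $\Phi_r-\Phi_r(z)\le\psi-\psi(z)$ and $\Delta\psi\lesssim r^{-1+2\mu}$. Average over $\partial B(z,2L)$ and use Jensen's formula. Since $\Delta\Phi_r\ge0$,
$$\int_{B(z,L)}\operatorname{tr}S\lesssim L^2r^{-1+2\mu}.$$
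By (23) and the lower bound on $\Gamma_{11}$, it follows for $\ell\le L\le r^{1-2\mu}/16$ that
$$\int_{B(\pm z,L)}\overline{e[Y]}\lesssim L^2r^{-1+2\mu},\qquad\int_{B(\pm z,L)}(u^2)_\partial\lesssim Lr^{-1+3\mu}.$$

Sum these bounds over dyadic $L$ with weights $(\ell/L)^4$. Outside the largest ball, use $\omega_{\pm z,\ell}\lesssim r^{-4\sigma+8\mu}\omega_{0,r}$ and (16). For every $z'$ within $6\ell$ of $\pm z$ we obtain
$$g(z',\ell)+(\|u\|_{z',\ell}^2)_\partial\lesssim r^{-\sigma+3\mu}+r^{-3\sigma+8\mu}.$$
For large $r$, Lemma 6 applies at every such $z'$ and gives $\hat\alpha(z)\lesssim r^{-\sigma/16}$. Since $\mu=\sigma/100$, this contradicts (26). So (25) holds.

**Step 4. Comparison of consecutive scales.** Suppose $2r\le\epsilon T$, and let $\kappa'=\kappa_{\ell(2r)}$. Subharmonicity and (25) give, on $B_{2r}$,
$$\Phi[\kappa'*S]=\kappa'*\Phi_r-(\kappa'*\Phi_r)(0)\ge\Phi_r-CA_rr^{1-\mu}.\tag{27}$$
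The entry $\kappa'*\Gamma_{11}$ is bounded by a function of $x_2$ whose integral is at most $3\int_\square\Lambda$, and it enters $\Phi$ with the factor $x_2^2$. The same holds for $\Gamma_{22}$ with $x_1$. Hence on $B_{2r}$,
$$\Phi[\kappa'*\Gamma]\lesssim r(\Xi_r+d_r).$$

We also need to change the frequency cutoff. We claim that on $B_{2r}$,
$$\varphi_{2r}*\overline{\Sigma_{m}}\le\varphi_{2r}*\overline{\Sigma_{m(2r)}}+Cr^{-1}\Xi_r\,\mathrm{Id}.\tag{28}$$
We may assume $m(2r)\ge2m$. Fix $z$ and let $\zeta=\varphi_{2r}(z-\cdot)^{1/2}$. Since $\varphi_{2r}\ge0$, we have $|\nabla\zeta|^2\lesssim\|\nabla^2\varphi_{2r}\|_\infty\lesssim\ell^{-4}$. Let $v$ be a directional derivative of $Q_{m(2r)}Z$. As $0\le Q_m\le1$,
$$\|\zeta Q_mv\|_2\le\|\zeta v\|_2+\|[\zeta,P_m]v\|_2\le\|\zeta v\|_2+Cm\ell^{-2}\|v\|_{z,\ell}.$$
Squaring and integrating in time gives an error $Cm\ell^{-3}rG_R\lesssim r^{-1}\Xi_r$. This proves (28).

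Recall that $\varphi_{2r}=\kappa'*\varphi_r$, that $\mathcal C$ does not depend on $m$, and that the terms added in Step 2 are nonnegative. We therefore have
$$\Phi[\kappa'*S]\le\Phi_{2r}+Cr(\Xi_r+d_r)\qquad\text{on }B_{2r}.$$
By (25) at scale $2r$, $\Phi_{2r}\le2rA_{2r}(1+r^{-\mu})$ on this ball. Combining with (27) and (24),
$$A_r\le A_{2r}+C(\Xi_r+d_r+d_{2r}).$$

**Step 5. Conclusion.** At the largest scale, $g(0,r)\lesssim T\delta^2/r\lesssim\delta^2/\epsilon$. Summing the last inequality and using (21) and (24),
$$A_r\lesssim\mathcal B:=\delta^2/\epsilon+(\epsilon+R^{-\mu})G_R+R^{-1/4}M^2 .$$
Jensen's formula at the origin and (23) give
$$\int_{B_{r/2}}\overline{e[Q_{m(r)}Z]}\lesssim r\mathcal B.$$
For dyadic $r>\epsilon T$ this bound is trivial, so it holds for all dyadic $r\ge R$.

Let $R\le s\le r$. Then $Q_{m(s)}Z$ equals $Q_{m(r)}Z$ or $Q_{m(s)}Q_{m(r)}Z$. The rapid decay of the kernel of $P_{m(s)}$ gives
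$$\int_{B_{r/4}}\overline{e[Q_{m(s)}Z]}\lesssim r\mathcal B+r^{1-\nu}G_R\lesssim r\mathcal B.$$
Summing over dyadic $r\ge s$ with weights $(s/r)^4$ yields $g(0,s)\lesssim\mathcal B$. Since $I_0$ was arbitrary, $G_R\lesssim\mathcal B$. Taking $\epsilon$ small and $R$ large proves (20). ∎

## 6. The linearized equation

Identify $\mathbb C$ with $\mathbb R^2$, write $\mathsf J$ for rotation by $\pi/2$, and complexify. For $\xi=v_1V+v_2\mathsf JV$ and $3\le R\le\infty$, put
$$\|\xi\|_{(R)}^2=\|\xi\|_{H^1(B_3)}^2+\int_{2<|x|<R}\frac{|\nabla v_1|^2+|\nabla v_2|^2+|v_1|^2}{|x|}\,dx .$$
Let $\mathcal K=\operatorname{span}\{\partial_1V,\partial_2V,\mathsf JV\}$. Its elements satisfy $\mathsf L\xi=0$ and $\|\xi\|_{(\infty)}<\infty$.

**Proposition 8.** *Let $\tau\in\mathbb R$, $\xi_0\in\mathcal K$ and $\|\xi\|_{(\infty)}<\infty$. If $i\tau\mathsf J\xi-\mathsf L\xi=\mathsf J\xi_0$, then $\xi\in\mathcal K$.*

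The propagation of signs from infinity used below is due to [CGP]; see also [IMS]. The translation mode is used as a weight in [dPFK] and, for ground states, in [K].

*Proof.* By ellipticity, $\xi$ is smooth. The Poincaré inequality on dyadic annuli gives $\int_{B_R}|\xi|^2\lesssim R^3$ for large $R$.

**Reduction to $\xi_0=0$.** If $\tau\ne0$, subtract $\xi_0/(i\tau)$ from $\xi$.

If $\tau=0$, write $\xi_0=\mathbf c\cdot\nabla V+c_0\mathsf JV$ and test the equation against $\chi(x/R)\partial_jV$. The function $\mathsf L(\chi(x/R)\partial_jV)$ is supported where $|x|\simeq R$ and is of size $R^{-3}$. So the left side tends to $0$. Since $\int\mathsf J\partial_1V\cdot\partial_2V=\pi$ and $V\cdot\partial_jV$ is odd, we get $\mathbf c=0$.

Next test against $\zeta(x/R)V$, where $\zeta\ge0$ is a radial bump supported in an annulus. The image of this function under $\mathsf L$ is a bounded multiple of $V$. Hence $|c_0|R^2\lesssim\int_{|x|\simeq R}|v_1|\lesssim R^{3/2}$, so $c_0=0$.

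**Separation of variables.** In this proof, $f$ and $g$ denote the $n$-th angular Fourier coefficients of $\rho v_1$ and $i\rho v_2$. They are smooth on $[0,\infty)$, and $\int^\infty|f|^2dr<\infty$. Put
$$\Delta_r=\partial_r^2+r^{-1}\partial_r,\qquad q=\Delta_r\rho/\rho=r^{-2}-1+\rho^2,\qquad\Omega=\tau+2n/r^2 .$$
Then
$$\Delta_rf=(q+n^2r^{-2}+2\rho^2)f+\Omega g,\qquad\Delta_rg=(q+n^2r^{-2})g+\Omega f.\tag{29}$$
We may take $f,g$ real. Using $(\tau,n,g)\mapsto(-\tau,-n,-g)$, we may also take $\tau\ge0$.

The positive pair $(f_0,g_0)=(\rho',\rho/r)$ solves (29) with $\tau=0$ and $n=-1$. Let
$$\mathcal W=r\big(ff_0\,(f/f_0)'+gg_0\,(g/g_0)'\big).$$
Then $\mathcal W(0)=0$, and
$$\begin{aligned}\frac{\mathcal W'}r={}&f_0^2\big((f/f_0)'\big)^2+g_0^2\big((g/g_0)'\big)^2+\frac{n^2-1}{r^2}(f^2+g^2)\\&+\frac2{r^2}\Big(\frac{g_0}{f_0}f^2+\frac{f_0}{g_0}g^2\Big)+2\Omega fg.\end{aligned}\tag{30}$$
For $n\ne0$, the third and fourth terms sum to at least $2(n^2+1)|fg|/r^2$. So $\mathcal W'\ge0$ wherever $\Omega fg\ge0$ or $|\Omega|\le2|n|/r^2$.

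**The case $\tau>0$.** The vector $y=\sqrt r\,(f,g)$ solves
$$y''=\Big(\begin{pmatrix}2&\tau\\\tau&0\end{pmatrix}+O(r^{-2})\Big)y.$$
Levinson's theorem [CL, Ch. 3, Theorem 8.1] says that an integrable perturbation of a constant first-order system with simple eigenvalues has a basis of solutions asymptotic to those of the constant system. Here one solution grows, two oscillate and one decays.

Both eigenvectors of the matrix have nonzero first entry. So the condition $\int^\infty f^2dr<\infty$ leaves only the exponentially decaying solution. Its eigenvector has positive entries. If $(f,g)\neq0$, we may thus assume $f,g>0$ for large $r$.

Rewrite (29) as
$$\big(r\rho^2(f/\rho)'\big)'=r\rho\big((n^2r^{-2}+2\rho^2)f+\Omega g\big),\qquad\big(r\rho^2(g/\rho)'\big)'=r\rho\big(n^2r^{-2}g+\Omega f\big).\tag{31}$$
Integrate from infinity. As long as $\Omega\ge0$ and $f,g>0$, both $f/\rho$ and $g/\rho$ increase as $r$ decreases. So $f,g>0$ on the whole interval $\{\Omega\ge0\}$.

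If $n=0$, then $r\rho^2(f/\rho)'$ is strictly increasing and vanishes at both $0$ and $\infty$, which is impossible. If $n\ne0$, then $|\Omega|\le2|n|/r^2$ wherever $\Omega<0$. So $\mathcal W'\ge0$ everywhere, with strict inequality for large $r$. This contradicts $\mathcal W(0)=\mathcal W(\infty)=0$.

**The case $\tau=0$, $n=0$.** Smoothness of $\xi$ gives $f(0)=0$. By (31), $g$ is a multiple of $\rho$. Also $r\rho f(f/\rho)'$ is nondecreasing and vanishes at $0$, so $(f/\rho)^2$ is nondecreasing. Hence $f=0$. This is the mode $\mathsf JV$.

**The case $\tau=0$, $n\ne0$.** Let $y=(f^2+g^2)^{1/2}$. We have $q=O(r^{-4})$ and $4|nfg|r^{-2}\le f^2+4n^2g^2r^{-4}$. So for large $r$, (29) gives $\Delta_ry\ge\frac9{16}r^{-2}y$ where $y>0$.

The growth bound on $\xi$ gives $\liminf r^{-3/4}y=0$. Comparison with $Cr^{-3/4}+\epsilon r^{3/4}$ then yields $y\lesssim r^{-3/4}$. Since $f_0'/f_0$ and $g_0'/g_0$ are bounded, $\int_R^{2R}\mathcal W\,dr/r\to0$.

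As $\mathcal W$ is nondecreasing, $\mathcal W\equiv0$. By (30), either $(f,g)=0$, or $|n|=1$ and $(f,g)$ is a multiple of $(f_0,-ng_0)$. These are the translation modes. ∎

**Corollary 9.** *Given $R\ge3$ and $\epsilon>0$, there is $R'\ge R$ such that*
$$\|\xi\|_{L^2(B_R)}\le\epsilon\|\xi\|_{(R')}+R'\|i\tau\mathsf J\xi-\mathsf L\xi-\mathsf J\xi_0\|_{H^{-1}(B_{R'})}$$
*for all $\tau\in\mathbb R$, all $\xi_0\in\mathcal K$, and all $\xi\in H^1(B_{R'})$ satisfying (2).*

*Proof.* Otherwise there are counterexamples $(\xi_j,\tau_j,\xi_{0,j})$ with $R'=j$ and $\|\xi_j\|_{L^2(B_R)}=1$. Then $\|\xi_j\|_{(j)}\le1/\epsilon$, and the residuals tend to $0$. A subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to some $\xi\ne0$. The limit satisfies (2) and $\|\xi\|_{(\infty)}<\infty$.

Test the residuals against $\chi\mathsf J\mathcal K$. By (2) the term containing $\tau_j$ drops out, so $\xi_{0,j}$ is bounded. Since $\xi\ne0$, $\tau_j$ is bounded too. Passing to the limit, Proposition 8 gives $\xi\in\mathcal K$. Then (2) forces $\xi=0$, a contradiction. ∎

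## 7. Proof of Theorem 1

Assume (16) and let $|I|\le T$. The Poincaré inequality gives $\int_I\|\xi\|_{H^1(B_R)}^2\le C_RM^2$. Also
$$\int\langle x\rangle^{-1-\beta}u^2\simeq\lambda^2+\int\langle x\rangle^{-1-\beta}(|\nabla w|^2+\eta^2).$$
Sum (19) over dyadic radii beyond a large fixed $R_0$, and absorb the resulting term $CR_0^{-1/5}M^2$. This gives
$$M^2\lesssim\delta^2+\sup_{|I|\le T}\int_I\|\xi\|_{H^1(B_{R_0})}^2.\tag{32}$$

**The $L^2$ norm.** For $|x|\ge2$ we have $|\nabla w|=|\nabla v|$ and $\eta=2v_1+|v|^2$, where $v=(v_1,v_2)$. Hence
$$\int_I\|\xi\|_{(R')}^2\le CM^2+C_{R'}\delta^2,$$
with $C$ independent of $R'$.

Let $\zeta(t)$ be a cutoff equal to $1$ on $I$, supported within distance $1$ of $I$, with $|\zeta'|\lesssim1$. Apply Corollary 9 to the time Fourier transform of $\zeta\xi$. By (3), for a suitable $\xi_0$ the residual is the transform of $\zeta'\mathsf J\xi+\zeta\mathcal Q$. Plancherel's theorem, (4) and (16) give
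$$\int_I\|\xi\|_{L^2(B_{2R})}^2\le C\epsilon^2M^2+C_{R,\epsilon}\delta^2.\tag{33}$$

**The gradient.** Use identity (15) for $\xi$, with $\partial_t$ in place of $D$. By (3),
$$\mathsf f=i\dot a\cdot\nabla V+\dot\gamma V+\mathcal Q+O(|\xi|).$$
Test against $\chi(x/R)\,x/\langle x\rangle$. Use (4), and $|\nabla\xi|\lesssim|\nabla w|+|\xi|$ for $|x|\ge2$. We get
$$\int_I\int_{B_R}\frac{|\nabla\xi|^2}{\langle x\rangle^{3}}\le\frac CR\int_I\int_{B_{2R}}|\nabla w|^2+C_R\Big(\delta^2+\delta M^2+\int_I\|\xi\|_{L^2(B_{2R})}\|\xi\|_{H^1(B_{2R})}\Big).$$
By (19), the first term on the right is at most $C\delta^2+CR^{-1/5}M^2$. With (32) and (33), for $R\ge R_0$,
$$M^2\le\big(CR^{-1/5}+C_R(\epsilon+\delta)\big)M^2+C_{R,\epsilon}\delta^2.$$
Choose $R$ large, then $\epsilon$ and $\delta$ small. Together with Proposition 7, this shows that (16) implies
$$M^2+G_1\le C_*\delta^2,$$
with $C_*$ independent of $T$.

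**The bootstrap.** Let $\mathcal N(T)=M^2+G_1$. Then $\mathcal N(1)\lesssim\delta^2$ and $\mathcal N(2T)\le2\mathcal N(T)$. If $\delta$ is small, so that $\mathcal N(1)\le 2$ and $C_*\delta^2\le1$, induction gives $\mathcal N(2^j)\le C_*\delta^2$ for all $j$. Hence
$$\int_{\mathbb R}\int\langle x\rangle^{-1-\beta}u^2\lesssim\delta^2.\tag{34}$$
With (4), this is the estimate of Theorem 1.

**Convergence.** For each $R$, the function $t\mapsto\|\xi(t)\|_{L^2(B_R)}$ is square integrable. It is uniformly continuous, because $\xi$ is bounded in $H^1_{\rm loc}$ and $\partial_t\xi$ is bounded in $H^{-1}_{\rm loc}$. So it tends to $0$. The remaining assertions follow from (4), the uniform bound in $H$, and interpolation. ∎

## 8. Proof of Theorem 2

For small $\epsilon>0$, let
$$\Psi_0=Ve^{i\theta_0},\qquad\theta_0=\epsilon\,(1-\chi(x/4))\log\log|x| .$$
Then $\Psi_0\in\mathcal E$, and
$$d(\Psi_0,V)^2\lesssim\int|\nabla\theta_0|^2+\langle x\rangle^{-4}\theta_0^2\lesssim\epsilon^2.$$
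Since $\Psi_0=V$ on $B_4$, we have $a(0)=0$ and $\gamma(0)=0$. The solution is odd in $x$, so local uniqueness of the parameters gives $a\equiv0$. By Theorem 1 and the continuity of $\gamma$, it suffices to show that $\gamma$ is unbounded on $[0,\infty)$.

As $\dot a=0$, the proof of (6) works with $k=u/\langle x\rangle$. By (34), this $k$ belongs to $L^2(\mathbb R\times\mathbb R^2)$.

Let $T$ be large and dyadic, let $0\le t\le T$, and put $Z^m=(P_m-P_{2m})Z$. Since $\theta(t,0)=\gamma(t)$, with $\nabla\theta$ bounded and $h$ bounded in $L^2$,
$$\gamma(t)=P_1Z_2(t,0)+O(1)=P_TZ_2(t,0)+\sum_{1\le m<T}Z_2^m(t,0)+O(1).$$

**The main term.** At $t=0$ we have $w=e^{i\theta_0}$. Since $\kappa$ is radial, $|Z(0)-i\theta_0|\lesssim\langle x\rangle^{-2}$. By (6), $|\partial_tP_TZ_2|\lesssim1/T$. So
$$P_TZ_2(t,0)=\epsilon\log\log T+O(1).$$

**The terms with $m\le T^{3/4}$.** We have $|Z_2^m(t,0)|\lesssim\|u\|_{0,m}$. By (34), its average over $[0,T]$ is $\lesssim(m^{1+\beta}/T)^{1/2}$. These averages have bounded sum.

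**The terms with $T^{3/4}<m<T$.** Let $y_m^2=\|\nabla Z^m\|_2^2+2\|Z_1^m\|_2^2$. By Bernstein's inequality, $|Z_2^m(t,0)|\lesssim y_m(t)$. The energy estimate for (6) gives
$$y_m(t)\lesssim y_m(0)+\int_0^T(m^{-2}+m^{-1}\|k\|_2)\,dt\lesssim y_m(0)+T^{-1/4}.$$
To estimate $y_m(0)$, note that
$$\|\chi(\cdot/m)\nabla\theta_0\|_1\lesssim\frac m{\log m},\qquad\big\|\nabla\big((1-\chi(\cdot/m))\nabla\theta_0\big)\big\|_2\lesssim\frac1{m\log m},$$
and that $Z(0)-i\theta_0\in L^{3/2}$. Bernstein's inequalities give $y_m(0)\lesssim1/\log m$. There are $O(\log T)$ such terms, so their sum is bounded.

We conclude that
$$\frac1T\int_0^T\gamma(t)\,dt=\epsilon\log\log T+O(1),$$
so $\gamma$ is unbounded. ∎
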